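\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}

\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\out}{out}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Bhat}{\widehat{B}}

\title{Polylogarithmic Bounds for Online Single-Source Survivable\\ Network Design with Arbitrary Requirements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
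In online single-source survivable network design, a graph with $m$ edges, edge costs and a root is known in advance. Terminals then arrive, each with its own requirement $r$, and we must at once buy enough edges to give the terminal $r$ edge-disjoint paths to the root. No edge can be bought twice. The problem contains online Steiner tree and online weighted tree augmentation. Gupta, Krishnaswamy and Ravi (SICOMP 2012) obtained a competitive ratio that is linear in the largest requirement, and later work removed this dependence only by supplying fewer paths than were requested. We show that no such loss is necessary: there is a randomized $O(\log^{14} m)$-competitive algorithm that meets arbitrary, non-uniform requirements exactly. The algorithm is obtained through the minimax theorem and is not claimed to run in polynomial time. The main step is a splitting lemma for nested flow problems. It says that, after a moderately priced purchase, two independent random sets of requests can be served separately for almost the cost of serving them together.
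\end{abstract}

\section{Introduction}

The input to the \emph{survivable network design problem} (SNDP) is an undirected multigraph $G=(V,E)$ with $n$ vertices, $m$ edges and costs $c_e\ge 0$, together with requests $(s_i,t_i,r_i)$. A solution is a set of edges that contains $r_i$ edge-disjoint $s_i$--$t_i$ paths for every $i$. The instance is \emph{single-source} if all the $s_i$ equal a given root $\rho$, and \emph{uniform} if all the $r_i$ are equal. Offline, Jain's algorithm \cite{Jain} is a $2$-approximation however large the requirements are.

In the online problem the graph and its costs are known, the requests are revealed over time, and each request must be served on arrival by irrevocable purchases. When $r_{\max}=\max_i r_i$ is $1$, the optimal competitive ratio is $\Theta(\log n)$ \cite{IW,BC}. For general requirements, Gupta, Krishnaswamy and Ravi \cite{GKR} gave a randomized $\tilde O(r_{\max}\log^3 n)$-competitive algorithm. Naor, Umboh and Williamson \cite{NUW} settled the special case of weighted tree augmentation (WTAP) with a ratio of $\Theta(\log n)$. They presented this as a step towards the general problem, and pointed out that no known lower bound forces any dependence on $r_{\max}$.

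That dependence has so far been removed only by weakening the guarantee. Dehghani et al.\ \cite{DEHLS} obtain polylogarithmic ratios while supplying about half of the requested paths. Hajiaghayi and Seddighin \cite{HS} supply a $1/(1+\eta)$ fraction with ratio $O(\eta^{-1}\log n\log^2 m)$, and leave open whether a polylogarithmic ratio is possible for exact connectivity. For general edge costs, every published bound for exact connectivity that we know of is at least linear in $r_{\max}$, even for single-source instances.

Non-uniform requirements make the single-source problem much richer than it may appear. For example, it contains online WTAP with arbitrary pairs. Root the tree, and replace the edge $e$ above a vertex $v$ by $M_v=n-\mathrm{depth}(v)$ free parallel edges. The request $(\rho,v,M_v+1)$ is then served if and only if some bought link covers $e$.

\subsection{Our Results}

We answer the question for single-source instances with arbitrary requirements.

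\begin{theorem}\label{thm:main}
Online single-source SNDP has a randomized algorithm that always meets every requirement exactly and is $O(\log^{14} m)$-competitive against an oblivious adversary.
\end{theorem}

\noindent The requirements may differ from request to request, a terminal may return with a higher requirement, and $r_{\max}$ need not be known. On simple graphs the ratio is $O(\log^{14} n)$. Together with the $\Omega(\log n)$ lower bound of \cite{GKR}, this shows that the optimal randomized ratio there is $(\log n)^{\Theta(1)}$.

For arbitrary pairs, we can keep a set of roots and add both ends of a request to it whenever neither end is present. Running one copy of the algorithm for each root gives the following.

\begin{corollary}
Online SNDP has a randomized $O(\tau\log^{14} m)$-competitive algorithm, where $\tau$ is the vertex cover number of the graph formed by the requested pairs.
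\end{corollary}

We stress what is not proved. The question remains open for unrestricted pairs. Also, Theorem~\ref{thm:main} concerns the competitive ratio alone: the algorithm is computable, but it comes from solving a very large zero-sum game. We have not tried to optimize the exponent.

\subsection{Our Techniques}

By the minimax theorem, we may assume that the request sequence has a known distribution, with arbitrary correlations. We divide time into dyadic blocks. At the start of each block we sample possible futures and buy edges for them. The quantity to control is the offline cost of serving what is still to come in a block. If the sum of these costs grew by a constant factor each time the blocks were halved, the total loss would be polynomial. We therefore need a growth factor of $1+O(1/\log m)$, and we obtain it from two ingredients.

\begin{enumerate}
\item {\bf Reduction to chains.} We may assume that all requirements are close to some $k$. Making every terminal $k$-connected to the root is then fairly easy. The cuts that remain deficient are nearly minimum, which strongly restricts how they can separate terminals. We use this to distribute them among \emph{channels}, in each of which the requests are linearly ordered with high probability. Each channel pays for its own solution, and the total overhead is polylogarithmic.

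\item {\bf Splitting a chain.} Given two independent random request sets $X$ and $Y$, we buy optimal solutions for polylogarithmically many samples of them. Afterwards, a joint solution for fresh sets $X$ and $Y$ decomposes into augmenting paths, each of which helps an interval of the linear order. An interval that matters to both $X$ and $Y$ almost always matters to the samples as well. Measured in dual prices, this cannot happen much, since otherwise further samples would keep lowering the residual cost. So the joint solution can be divided between $X$ and $Y$ with almost no loss.
\end{enumerate}

The factor $r_{\max}$ in \cite{GKR,HS} is the logarithm of a number of cuts, up to logarithmic factors. Our proof never takes a union bound over all cuts.

\subsection{Other Related Work}

The $O(\log n)$ bound of \cite{NUW} has been extended to augmenting any $k$-edge-connected graph by one, by Garg and Subramanian \cite{GS} for unit costs and by Garg, Hommelsheim and Lindermayr \cite{GHL} for general costs. See \cite{HSUZ} for cut arrivals and \cite{LMT} for vertex connectivity. Both \cite{NUW} and \cite{GHL} reduce their problems to chains, and our anchors play a role similar to that of the pivots in \cite{GHL}.

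Kesselheim, Molinaro, Patton and Singla \cite{KMPS} use the minimax theorem to design online algorithms for fractional problems. Buying solutions for sampled futures is the idea of boosted sampling, due to Gupta, P\'al, Ravi and Sinha \cite{GPRS}. We also borrow the use of splitting-off to remove Steiner vertices \cite{GB}, an inequality from the theory of near-minimum cuts \cite{Ben}, the isolation of terminals by sampling \cite{LP}, coloring by Gaussian thresholds \cite{KMS}, and flows with nested source sets \cite{Meg,GGT}.

\subsection{Organization of the Paper}

Section~\ref{sec:prelim} reduces the problem to a distributional one and sets up the sampling. Section~\ref{sec:first} provides the common part of the requirements. Section~\ref{sec:chains} gives the reduction to chains and the algorithm, and analyzes it assuming the splitting lemma. That lemma is proved in Section~\ref{sec:split}.

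\section{Preliminaries}\label{sec:prelim}

A request is a pair $q=(v_q,r_q)$ with \emph{terminal} $v_q\ne\rho$. We assume that $G$ contains $r_q$ edge-disjoint paths from $v_q$ to $\rho$.

\paragraph*{Notation}
A \emph{cut} is a set $S\subseteq V\setminus\{\rho\}$. We write $\delta(S)$ for the set of edges with exactly one end in $S$, and $d_H(S)=|H\cap\delta(S)|$ for $H\subseteq E$. A vertex is \emph{$k$-connected in $H$} if $d_H(S)\ge k$ for all cuts $S$ containing it. For a vertex set $R\ni\rho$, we say that $H$ \emph{joins $q$ to $R$} if $d_H(S)\ge r_q$ for every cut $S$ that contains $v_q$ and is disjoint from $R$. By Menger's theorem, serving $q$ means joining it to $\{\rho\}$. Sets of requests may contain repetitions, and $V(X)$ is the set of terminals of $X$.

\paragraph*{Simplifying assumptions}
We use $m$ only as an upper bound on $|E|$ and on $n-1$, so we may take it larger than any absolute constant. Put
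\[
h=\lceil\log_2(2m)\rceil \qquad\text{and}\qquad \eps=\frac{1}{1000h}.
\]
There are at most $\sum_v\deg(v)\le 2m$ distinct requests. We ignore repeated requests in the input and append empty steps, so that it has exactly $2^h$ steps. The rest of the paper proves the following statement.

\begin{proposition}\label{prop:bayes}
Fix an integer $k\ge1$ and a distribution over inputs whose requirements all lie in $[k,(1+\eps)k]$. There is a randomized online algorithm that serves every request and has expected cost at most $O(h^{12})\,\Ex[\OPT]+c(E)/m$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The possible requirements are covered by $O(h^2)$ ranges of the form $[k,(1+\eps)k]$. We handle each range separately, so it suffices to be $O(h^{12})$-competitive on one of them.

Let $\Lambda=O(h^{12})$ be the factor in Proposition~\ref{prop:bayes}. Consider the finite zero-sum game in which one player picks a feasible deterministic online algorithm, the other picks an input, and the payoff is the algorithm's cost minus $\Lambda\OPT$. By the proposition, its value is at most $c(E)/m$. (If the input leaves the support of the distribution, the algorithm of the proposition buys all of $E$.) By the minimax theorem, a single randomized algorithm has expected cost at most $\Lambda\OPT+c(E)/m$ on every input.

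We remove the additive term by doubling. While the optimum for the requests so far is zero, we buy only free edges. When it enters $(2^{j-1},2^j]$, we start a new copy of the algorithm on the edges of cost at most $2^j$ and give it all requests so far. This copy runs until the optimum exceeds $2^j$, and its expected cost is at most $(\Lambda+1)2^j$. The sum over $j$ is $O(\Lambda)\OPT$.
\end{proof}

\paragraph*{Forecasts}
From now on the input is a random process with a known law. A step of the process may carry other data besides its request. The set of all $2^h$ steps is a \emph{block}, and each block $\beta$ with more than one step consists of two blocks of equal length, its first half $\beta_0$ and its second half $\beta_1$. The blocks of a given length form a \emph{level}.

\begin{definition}[Forecast]
Let $\beta$ be a block and $\sigma$ a possible outcome of the steps before it. If $\beta$ is a single step, a \emph{forecast} for $(\beta,\sigma)$ consists of the request, if any, obtained by simulating that step conditionally on $\sigma$. Otherwise it is the union of two independent parts $X_0$ and $X_1$. The part $X_0$ is a forecast for $(\beta_0,\sigma)$. To draw $X_1$, we extend $\sigma$ to $\sigma'$ by simulating the steps of $\beta_0$, and then take a forecast for $(\beta_1,\sigma')$.
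\end{definition}

When $\sigma$ is not mentioned, it is the true history. The point of the definition is that the two parts of a forecast are independent given $\sigma$, although the two halves of the true block need not be.

\begin{lemma}\label{lem:sim}
Suppose that each step $t$ has a weight $g_t\ge0$ determined by the first $t$ steps. The steps simulated in drawing a forecast for $\beta$ have expected total weight at most $(h+1)\sum_{t\in\beta}\Ex[g_t]$.
\end{lemma}

\begin{proof}
Step $t$ is simulated once as a single-step block, and once for each block within $\beta$ that has $t$ in its first half. Each time, the simulated step and its history have the same law as the first $t$ true steps.
\end{proof}

Our algorithms sample as follows. When a half $\beta_a$ of $\beta$ begins, they draw a \emph{sibling sample}: a fresh copy of the part $X_{1-a}$ of a forecast for $\beta$. It is based on the history at the start of $\beta$, even when $a=1$. Let $R_\beta$ consist of $\rho$ and the terminals of the sibling samples drawn for $\beta$ and for the blocks containing it. For the largest block, $R_\beta=\{\rho\}$.

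Let $T$ be a forecast for the largest block, and let $T_\beta$ be the portion of it that is drawn for $\beta$. Fix $\beta$. The sibling samples just mentioned, together with a forecast for $\beta$, have the same joint law as the corresponding portions of $T$. Indeed, the true history takes the place of the history that $T$ simulates on its way down to $\beta$. So in expectations that concern one block $\beta$, we may identify its forecast with $T_\beta$, and $R_\beta$ with $\{\rho\}\cup V(T\setminus T_\beta)$. If $\beta$ is a single step, the true request can serve as the forecast.

\paragraph*{Shares}
The next lemma divides the cost of serving $T$ among its terminals. It uses three known results.
\begin{itemize}
\item For a covering LP with $m$ variables and nonnegative data whose constraints arrive online, a deterministic algorithm maintains a nondecreasing feasible solution of cost $O(\log m)$ times the optimum \cite{BN}.
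\item If $x\in[0,1]^E$ satisfies the cut constraints of an SNDP instance, then the instance has a solution of cost at most $2\sum_e c_ex_e$ \cite{Jain}.
\item In a multigraph with all degrees even, the edges at any vertex can be split off in pairs, replacing $aw$ and $wb$ by $ab$, so that the edge connectivity between every two other vertices is preserved \cite{Mader}.
\end{itemize}

\begin{lemma}\label{lem:shares}
There are edge sets $E_v$, $v\in V(T)$, depending on $T$, such that $\Ex\sum_v c(E_v)=O(h^2)\,\Ex[\OPT]$ and the following holds. For every $q\in T$ and every cut $S\ni v_q$, at least $r_q$ edges of $\bigcup_{v\in S\cap V(T)}E_v$ cross $S$.
\end{lemma}

\begin{proof}
Represent a request $q$ by the constraints $x(\delta(S)\setminus A)\ge r_q-|A|$, for all cuts $S\ni v_q$ and all $A\subseteq\delta(S)$ with $|A|<r_q$. Every integral solution satisfies them. Conversely, if $x$ satisfies them, then $\min(x,1)$ satisfies the cut constraints of $q$, as we see by taking $A=\{e\in\delta(S):x_e\ge1\}$.

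Run the online covering algorithm along every history simulated by $T$. Add up the increments that it makes in all simulated steps, and truncate the sum at $1$. The result satisfies the cut constraints of all of $T$. By Lemma~\ref{lem:sim}, its expected cost is $O(h^2)\,\Ex[\OPT]$. Round it to a solution $H$ of at most twice the cost.

Double the edges of $H$ and split off all vertices outside $V(T)\cup\{\rho\}$. The resulting edges correspond to edge-disjoint trails in the doubled graph. Let $E_v$ consist of the edges of $H$ on the trails that end at $v$. Then $\sum_v c(E_v)\le4c(H)$. If $v_q\in S$, at least $2r_q$ trails have exactly one end in $S$, and that end is a terminal. Each of these trails crosses $S$, and together they use each edge of $H$ at most twice.
\end{proof}

Call a terminal \emph{private to $\beta$} if it lies in $V(T_\beta)\setminus R_\beta$, and let $w_\beta$ be the sum of $c(E_v)$ over these terminals. A terminal is private to at most one block of each level. Hence, for every level,
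\begin{equation}\label{eq:w}
\sum_{\beta\text{ in the level}}\Ex[w_\beta]=O(h^2)\,\Ex[\OPT].
\end{equation}
A cut that avoids $R_\beta$ contains no terminals of $T$ other than those private to $\beta$. So Lemma~\ref{lem:shares} gives the following.

\begin{corollary}\label{cor:join}
All requests of $T_\beta$ can be joined to $R_\beta$ at total cost at most $w_\beta$.
\end{corollary}

\section{A First Layer of Uniform Connectivity}\label{sec:first}

\begin{lemma}\label{lem:first}
There is an online algorithm of expected cost $O(h^3)\,\Ex[\OPT]$ that makes every terminal $k$-connected on arrival.
\end{lemma}

\begin{proof}
When a half of $\beta$ begins, buy a cheapest edge set that joins the requests of its sibling sample to $R_\beta$. When a true request arrives in the single-step block $\beta$, join it to $R_\beta$ as cheaply as possible.

If all vertices of $R\setminus\{\rho\}$ are $k$-connected and $q$ is joined to $R$, then $v_q$ is $k$-connected. Indeed, a cut containing $v_q$ either contains a vertex of $R$ or is crossed by at least $r_q\ge k$ edges. By induction, all sampled and true terminals become $k$-connected. By Corollary~\ref{cor:join} the expected cost is at most $2\sum_\beta\Ex[w_\beta]$, and \eqref{eq:w} completes the proof.
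\end{proof}

This argument cannot meet different requirements exactly, since a cut containing a vertex of $R$ inherits only the connectivity of that vertex. The rest of the paper supplies the missing paths.

We call the algorithm of Lemma~\ref{lem:first} the \emph{first layer}, and we now regard its purchases as part of the input process. Thus each request $q$, true or simulated, carries a \emph{mark} $\Sigma_q$: the set of edges bought by the first layer in its history, up to and including its own step. The terminal $v_q$ is $k$-connected in $\Sigma_q$. We write $\Sigma(X)=\bigcup_{q\in X}\Sigma_q$. All forecasts, sibling samples and sets $R_\beta$ below refer to this marked process and use new randomness. Section~\ref{sec:prelim} applies to them unchanged.

\section{Reduction to Chains}\label{sec:chains}

Call a cut $S$ \emph{small in $H$} if $d_H(S)<(1+\eps)k$. Only small cuts can violate a request. A cut that is small in $H$ is also small in every subset of $H$.

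\subsection{Anchors}

\begin{lemma}\label{lem:three}
Let $v,u_1,u_2,u_3$ be distinct vertices that are $k$-connected in $H$. There are no three cuts $S_1,S_2,S_3$, small in $H$, with $S_i\cap\{v,u_1,u_2,u_3\}=\{v,u_i\}$ for each $i$.
\end{lemma}

\begin{proof}
Suppose that there are. Let $A_0=S_1\cap S_2\cap S_3$, and let $A_i$ be the set of vertices that lie in $S_i$ only. The membership vectors $111$, $100$, $010$, $001$ of these four sets are pairwise at Hamming distance two. So an edge crosses at least as many of the $S_i$ as of the $A_i$. Each $A_i$ is a cut containing a $k$-connected vertex. Hence $4k\le\sum_i d_H(A_i)\le\sum_i d_H(S_i)<3(1+\eps)k$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:isolate}
Let $W$ be a set of vertices that are $k$-connected in $H$. There is a family $\cU$ of $O(h^2)$ subsets of $W$ such that every cut that is small in $H$ and meets $W$ contains exactly one vertex of some $U\in\cU$.
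\end{lemma}

\begin{proof}
By Lemma~\ref{lem:three}, the small cuts shatter no four vertices of $W$. By the Sauer--Shelah lemma they have $O(n^3)$ different intersections with $W$. If an intersection has size in $[2^{i-1},2^i)$, a subset of $W$ sampled at rate $2^{-i}$ meets it in exactly one vertex with probability at least $1/8$. So $O(h)$ independent subsets for each of the $O(h)$ values of $i$ work with positive probability.
\end{proof}

\begin{definition}[Anchor]
An \emph{anchor} is a triple $\alpha=(u,D,H)$, where $D$ is a vertex set containing $\rho$, and $u\notin D$ is $k$-connected in the \emph{reference graph} $H\subseteq E$. An \emph{$\alpha$-cut} is a cut that contains $u$ and is disjoint from $D$. Two marked requests $q,q'$ \emph{conflict} at $\alpha$ if there are $\alpha$-cuts $S,S'$, small in $H\cup\Sigma_q\cup\Sigma_{q'}$, with $v_q\in S\setminus S'$ and $v_{q'}\in S'\setminus S$.
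\end{definition}

\subsection{Channels}

Conflicts are what prevents the requests from being linearly ordered. For example, take a cycle through $u$ and $\rho$ in which every edge has multiplicity $k/2$. Terminals on opposite sides of the cycle conflict. We separate conflicting requests by a coloring. The color of a request must not depend on the other requests, because we will compare requests from independent forecasts.

\begin{lemma}\label{lem:color}
For every anchor $\alpha$ there is a random coloring of all marked requests with $O(h)$ colors, such that any two fixed requests that conflict at $\alpha$ get the same color with probability at most $m^{-10}$.
\end{lemma}

\begin{proof}
Let $\alpha=(u,D,H)$, and fix $k$ edge-disjoint paths from $u$ to $\rho$ in $H$. For $A\subseteq V$, let $\Pi(A)$ be the set of those paths that have a vertex in $A$. Each path crosses each $\alpha$-cut an odd number of times. So an $\alpha$-cut that is small in $H$ is crossed more than once by fewer than $\eps k/2$ of the paths. Every other path meets it in a prefix.

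\begin{claim}\label{clm:half}
Let $S_1,\dots,S_4$ be $\alpha$-cuts, not necessarily distinct, that are small in $H\cup\Sigma_q$. If $A=(S_1\cap S_2)\setminus(S_3\cup S_4)$ contains $v_q$, then $|\Pi(A)|\ge(\frac12-6\eps)k$.
\end{claim}

\begin{proof}
Call a path regular if it crosses each $S_i$ exactly once. At least $(1-2\eps)k$ paths are regular. Hence each $S_i$ is crossed by at most $3\eps k$ edges of $H\cup\Sigma_q$ that are not on regular paths. At least $k$ edges of $H\cup\Sigma_q$ cross $A$, and each of them crosses some $S_i$. So at least $(1-12\eps)k$ of them lie on regular paths. A regular path meets $A$ in a subpath, if at all, and thus contains at most two of them.
\end{proof}

For a marked request $q$, consider all pairs $C,C'$ of $\alpha$-cuts that are small in $H\cup\Sigma_q$ and have $v_q\in C\setminus C'$. Let $\Pi_q$ be a smallest set of the form $\Pi(C\setminus C')$, or the empty set if there is no such pair.

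We show that $\Pi_q$ and $\Pi_{q'}$ are nearly complementary if $q$ and $q'$ conflict. Let $S,S'$ witness the conflict, and put $M=\Pi(S\setminus S')$ and $M'=\Pi(S'\setminus S)$. Two prefixes of a path are nested, so $|M\cap M'|\le\eps k$. By Claim~\ref{clm:half}, both $M$ and $M'$ have size at least $(\frac12-6\eps)k$. Hence both have size at most $(\frac12+7\eps)k$, and by minimality so do $\Pi_q$ and $\Pi_{q'}$. Now apply the claim to $(S\cap C)\setminus(S'\cup C')$, where $C,C'$ is the pair that defines $\Pi_q$. This gives $|\Pi_q\cap M|\ge(\frac12-6\eps)k$, and the same bound holds for $|\Pi_{q'}\cap M'|$. Therefore
\[
|\Pi_q\cup\Pi_{q'}|\ge(1-13\eps)k \qquad\text{and}\qquad |\Pi_q\cap\Pi_{q'}|\le27\eps k.
\]
Let $\chi_q\in\{-1,1\}^k$ be $1$ exactly on $\Pi_q$. The vectors $\chi_q$ and $\chi_{q'}$ agree in at most $40\eps k$ coordinates, so $\|\chi_q+\chi_{q'}\|_2^2\le160\eps k$.

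Draw independent standard Gaussian vectors $g_1,\dots,g_{50h}\in\mathbb{R}^k$. Color $q$ by the least $j$ with $\langle g_j,\chi_q\rangle\ge\sqrt k$, or by $0$ if there is none. A request gets color $0$ with probability at most $0.85^{50h}$. If conflicting requests $q,q'$ both get color $j\ge1$, then $\langle g_j,\chi_q+\chi_{q'}\rangle\ge2\sqrt k$, which has probability at most $e^{-1/(80\eps)}$. Finally, $0.85^{50h}+50h\,e^{-12.5h}\le m^{-10}$.
\end{proof}

\begin{definition}[Channel]
A \emph{channel} $\gamma$ is an anchor $\alpha$ together with one class of its coloring. An edge set \emph{serves $X$ in $\gamma$} if, for every $q\in X$ in this class, it has at least $r_q$ edges across every $\alpha$-cut containing $v_q$. Let $\phi_\gamma(B,X)$ be the least cost of a set $Z$ such that $B\cup Z$ serves $X$ in $\gamma$. For a set $\cC$ of channels, let
\[
\Psi_\cC(F,X)=\sum_{\gamma\in\cC}\phi_\gamma\bigl(F\cup\Sigma(X),X\bigr).
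\]
\end{definition}

The value $\phi_\gamma(B,X)$ is at most $c(E)$. It is nonincreasing in $B$ and nondecreasing in $X$. We can now state the main technical lemma. Let $K=36h^2$.

\begin{lemma}[Splitting Lemma]\label{lem:split}
Let $\cC$ be a set of at most $m^2$ channels, and let $F\subseteq E$ contain their reference graphs. Let $X$ and $Y$ be independent random sets of at most $2^h$ marked requests each. Put
\[
\psi=\Ex\,\Psi_\cC(F,X\cup Y) \qquad\text{and}\qquad \mu=\Ex\,c\bigl(\Sigma(X\cup Y)\setminus F\bigr).
\]
Let $\nu$ be the expected number of channels in $\cC$ whose class contains two conflicting requests of $X\cup Y_1\cup\dots\cup Y_K$, where the $Y_i$ are independent copies of $Y$. Then there is a random edge set $F^+\supseteq F$, independent of $X$ and $Y$, such that $\Ex\,c(F^+\setminus F)=O(h^5)(\psi+\mu)$ and
\[
\Ex\,\Psi_\cC(F^+,X)+\Ex\,\Psi_\cC(F^+,Y)\le\Bigl(1+\frac2h\Bigr)\psi+(2\nu+m^{-4})\,c(E).
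\]
\end{lemma}

\subsection{Algorithm}

Algorithm~\ref{alg:main} runs alongside the first layer. For each block $\beta$ it defines a set $F_\beta$ of bought edges and a set $\cC_\beta$ of channels. Both are empty for the largest block. Blocks that begin at the same time are processed from the longest to the shortest.

\begin{algorithm}
\caption{The second layer}\label{alg:main}
\begin{algorithmic}[1]
\FOR{each half $\beta_a$ of a block $\beta$, when $\beta_a$ begins}
\STATE Draw $F^+$ afresh from Lemma~\ref{lem:split}, applied to $\cC_\beta$, $F_\beta$ and the laws of the two parts of a forecast for $\beta$, given the history at the start of $\beta$
\STATE Draw the sibling sample $X'$
\STATE Buy $F^+\cup\Sigma(X')$, and let $F_{\beta_a}$ be this set together with all edges that the first layer bought in the steps before $\beta_a$
\STATE Take $\cU$ from Lemma~\ref{lem:isolate} with $W=V(X')\setminus R_\beta$ and $H=\Sigma(X')$
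\STATE For all $U\in\cU$ and $u\in U$, create the anchor $\bigl(u,\;R_\beta\cup(U\setminus\{u\}),\;\Sigma(X')\bigr)$ and draw its coloring by Lemma~\ref{lem:color}
\STATE Let $\cC_{\beta_a}$ consist of $\cC_\beta$ and all channels of the new anchors
\ENDFOR
\FOR{each true request $q$, arriving in the single-step block $\beta$}
\STATE Buy a cheapest edge set that joins $q$ to $R_\beta$
\STATE For each $\gamma\in\cC_\beta$, buy a set attaining $\phi_\gamma(F_\beta\cup\Sigma_q,\{q\})$
\ENDFOR
\end{algorithmic}
\end{algorithm}

We always have $|\cC_\beta|=O(h^4n)\le m^2$, and $F_\beta$ contains the reference graphs of $\cC_\beta$. So Lemma~\ref{lem:split} is applicable.

\subsection{Analysis of Algorithm}

\begin{lemma}\label{lem:feasible}
Every request is served on arrival, whatever the random choices are.
\end{lemma}

\begin{proof}
Let $q$ arrive in the single-step block $\beta^*$, and let $S\ni v_q$ be a cut. If $S$ avoids $R_{\beta^*}$, it gets $r_q$ edges when $q$ is joined to $R_{\beta^*}$. Otherwise there is a block $\beta$ with a half $\beta_a\supseteq\beta^*$ such that $S$ avoids $R_\beta$ but contains a terminal of the sibling sample $X'$ of $\beta_a$. If $S$ is not small in the bought graph $\Sigma(X')$, we are done. If it is small, then by Lemma~\ref{lem:isolate} it is an $\alpha$-cut for an anchor $\alpha$ created for $\beta_a$. The request $q$ lies in some color class of $\alpha$, and the purchase for that channel gives $S$ at least $r_q$ edges.
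\end{proof}

Let $X_\beta$ denote a forecast for $\beta$. Define
\[
\psi_\beta=\Ex\,\Psi_{\cC_\beta}(F_\beta,X_\beta) \qquad\text{and}\qquad \mu_\beta=\Ex\,c\bigl(\Sigma(X_\beta)\setminus F_\beta\bigr),
\]
where the expectations are over all randomness.

\begin{lemma}\label{lem:rec}
For every block $\beta$ with more than one step,
\[
\psi_{\beta_0}+\psi_{\beta_1}\le\Bigl(1+\frac2h\Bigr)\psi_\beta+O(h^3)\,\Ex[w_\beta]+3m^{-4}c(E).
\]
\end{lemma}

\begin{proof}
We first treat the channels inherited from $\beta$. Condition on $F_\beta$, $\cC_\beta$ and the history at the start of $\beta$. A forecast for $\beta_a$ then has the law of the part $X_a$ of a forecast for $\beta$, and it is independent of the set $F^+\subseteq F_{\beta_a}$. So Lemma~\ref{lem:split} bounds the contribution of these channels to $\psi_{\beta_0}+\psi_{\beta_1}$ by $(1+2/h)\psi_\beta+(2\,\Ex[\nu]+m^{-4})c(E)$. The anchors and the simulated requests do not depend on the Gaussian vectors of the colorings. There are at most $m^2$ anchors and at most $((K+1)2^h)^2\le m^4$ pairs of requests. Hence $\Ex[\nu]\le m^{-4}$ by Lemma~\ref{lem:color}.

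Next consider the channels created for $\beta_a$. Identify its forecast and its sibling sample with the two parts of $T_\beta$. Then $F_{\beta_a}\cup\Sigma(X_{\beta_a})$ contains $\Sigma(T_\beta)$. Fix $U\in\cU$. For $u\in U$, let $\alpha$ be the anchor created for $U$ and $u$. Let $N_u$ be the set of terminals of $T$ that lie in some $\alpha$-cut that is small in $\Sigma(T_\beta)$. These terminals are private to $\beta$, because $\alpha$-cuts avoid $R_\beta$. An $\alpha$-cut that is not small in $\Sigma(T_\beta)$ needs no more edges, and a small one has all its terminals in $N_u$. By Lemma~\ref{lem:shares}, each channel of $\alpha$ therefore contributes at most $\sum_{v\in N_u}c(E_v)$.

All terminals of $T_\beta$ are $k$-connected in $\Sigma(T_\beta)$. So by Lemma~\ref{lem:three}, no terminal lies in three of the sets $N_u$, $u\in U$. There are $O(h)$ colors and $O(h^2)$ sets $U$, so the new channels contribute $O(h^3)w_\beta$.
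\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bayes}]
Feasibility is Lemma~\ref{lem:feasible}. The largest block has $\psi_\beta=0$, and $(1+2/h)^h\le e^2$. There are $O(m)$ blocks. So Lemma~\ref{lem:rec} and \eqref{eq:w} give, for every level,
\[
\sum_{\beta\text{ in the level}}\psi_\beta=O(h^6)\,\Ex[\OPT]+O(m^{-3})\,c(E).
\]
The edges of $\Sigma(X_\beta)\setminus F_\beta$ are bought by the first layer in simulated steps. By Lemmas~\ref{lem:sim} and~\ref{lem:first}, the sum of $\mu_\beta$ over a level is $O(h^4)\,\Ex[\OPT]$.

At the starts of the two halves of $\beta$, the algorithm pays $O(h^5)(\psi_\beta+\mu_\beta)$ in expectation. For the request in a single-step block $\beta$, it pays at most $\Ex[w_\beta]+\psi_\beta$ in expectation, by Corollary~\ref{cor:join}. Summing over the $h+1$ levels and adding the first layer, we obtain $O(h^{12})\,\Ex[\OPT]+O(h^6m^{-3})\,c(E)$. The last term is at most $c(E)/m$.
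\end{proof}

\section{The Splitting Lemma}\label{sec:split}

It remains to prove Lemma~\ref{lem:split}. Section~\ref{sec:nested} collects three facts about linearly ordered requests. Section~\ref{sec:purchase} constructs $F^+$, and Section~\ref{sec:splitanalysis} analyzes it. We may assume that $c(E)>0$.

\subsection{Nested Sources}\label{sec:nested}

Fix a nonempty vertex set $D$ and vertices $v_0,\dots,v_s\notin D$, not necessarily distinct. For a \emph{position} $p\in\{0,\dots,s\}$, let $\cS_p$ be the family of vertex sets that contain $v_0,\dots,v_p$ and avoid $D$. For an edge set $B$, define the vector $\kappa(B)$ by $\kappa_p(B)=\min_{S\in\cS_p}d_B(S)$.

A \emph{flow in $B$} sends at most one unit along each edge of $B$, in either direction. Its net outflow must be nonnegative at $v_0,\dots,v_s$ and zero at all other vertices outside $D$. Let $\out_p(f)$ be the total net outflow of the set $\{v_0,\dots,v_p\}$. The net flow out of any $S\in\cS_p$ is at least $\out_p(f)$, so $\out(f)\le\kappa(B)$.

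Some integral flow has $\out(f)=\kappa(B)$. To build it, for $p=0,\dots,s$ in turn add a maximum flow from $v_p$ to $D$ in the residual network. An augmenting path never enters the set reachable from the earlier sources, since it could not leave that set. So after stage $p$, the set reachable from $v_0,\dots,v_p$ is a member of $\cS_p$ whose boundary is saturated, and $\out_p(f)=\kappa_p(B)$. Later stages do not change $\out_p(f)$. Apart from integrality, the same holds for fractional capacities.

\begin{lemma}\label{lem:intervals}
For all edge sets $B$ and $Z$, there are disjoint nonempty sets $P_1,\dots,P_N\subseteq Z\setminus B$ and intervals of positions $I_1,\dots,I_N$ such that $\kappa(B\cup Z)=\kappa(B)+\sum_a\one_{I_a}$ and, for every $J\subseteq\{1,\dots,N\}$,
\[
\kappa\Bigl(B\cup\bigcup_{a\in J}P_a\Bigr)\ge\kappa(B)+\sum_{a\in J}\one_{I_a}.
\]
\end{lemma}

\begin{proof}
Contract $D$ to a vertex $v_{s+1}$, and refer to a repeated source by its first position. Take integral flows $f$ in $B$ and $f'$ in $B\cup Z$ with $\out(f)=\kappa(B)$ and $\out(f')=\kappa(B\cup Z)$. Decompose $f'-f$ into unit paths and cycles that follow its direction on every edge, where each path runs from a vertex of positive net outflow to one of negative net outflow. If we add any subset of the paths to $f$, then each edge value and each net outflow lies between its values in $f$ and $f'$. The result is therefore a flow.

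A path from $v_i$ to $v_j$ raises $\out$ by one on $[i,j)$ if $i<j$, and lowers it by one on $[j,i)$ if $i>j$. There is no path of the second kind. Otherwise, adding only the paths of the first kind would give a flow in $B\cup Z$ that exceeds $\kappa(B\cup Z)$ at some position.

Let $I_a$ be the interval of the $a$-th path, and let $P_a$ be the set of its edges outside $B$. These sets are disjoint, because $|f'-f|\le1$ outside $B$. Adding the paths in $J$ to $f$ proves the inequality. The case $J=\{a\}$ shows that $P_a\ne\emptyset$.
\end{proof}

Give each position $p$ an integer requirement $r_p\le\kappa_p(E)$. For a set $Q$ of positions, let $\phi(B,Q)$ be the least cost of a set $Z$ with $\kappa_p(B\cup Z)\ge r_p$ for all $p\in Q$.

\begin{lemma}\label{lem:prices}
Let $B$ be an edge set and $Q$ a set of positions.
\begin{enumerate}
\item[(a)] There is a \emph{price vector} $y$, supported on $Q$ and with entries in $[0,c(E)]$, such that every edge set $Z$ satisfies
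$c(Z)\ge\phi(B,Q)+\langle y,\kappa(B\cup Z)-r\rangle$.
\item[(b)] If a random set $Q'\subseteq Q$ contains each element of $Q$ with probability at least $1-\eta$, then $\Ex\,\phi(B,Q')\ge(1-\eta)\phi(B,Q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the following LP, with variables $z\in[0,1]^{E\setminus B}$ and $\xi\in\mathbb{R}_{\ge0}^Q$.
\[
\boxed{
\begin{aligned}
\text{minimize}\quad&\sum_{e\notin B}c_ez_e+c(E)\sum_{p\in Q}\xi_p\\
\text{subject to}\quad&z(\delta(S)\setminus B)+\xi_p\ge r_p-d_B(S)&&\forall p\in Q,\ S\in\cS_p
\end{aligned}}
\]
We claim that its value is $\phi(B,Q)$. It is clearly no larger. Conversely, take a feasible $(z,\xi)$, and use capacity $1$ on $B$ and $z$ elsewhere. The flow constructed above has $\out_p\ge r_p-\xi_p$ on $Q$. So the LP value is at least the minimum of
\[
\sum_{e\notin B}c_e|f_e|+c(E)\sum_{p\in Q}(r_p-\out_p(f))^+
\]
over all flows $f$ in $E$. This is a circulation problem. Contract $D$, add a directed path $D\to x_s\to\dots\to x_0$, and add an arc $x_p\to v_p$ for the first occurrence of each source. The flow entering $x_p$ is then $\out_p(f)$. All arc costs are convex and piecewise linear with integer breakpoints, so there is an integral optimum. Either it pays a penalty of at least $c(E)\ge\phi(B,Q)$, or its support meets all requirements of $Q$. This proves the claim.

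For a nonnegative vector $\lambda=(\lambda_{p,S})$, let $\ell_e$ be the sum of $\lambda_{p,S}$ over all pairs with $e\in\delta(S)$, and put
\[
\val(\lambda)=\sum_{p,S}\lambda_{p,S}\bigl(r_p-d_B(S)\bigr)-\sum_{e\notin B}(\ell_e-c_e)^+.
\]
Since $c_e\ge\ell_e-(\ell_e-c_e)^+$, every edge set $Z$ satisfies
\begin{equation}\label{eq:weak}
c(Z)\ge\val(\lambda)+\sum_{p,S}\lambda_{p,S}\bigl(d_{B\cup Z}(S)-r_p\bigr).
\end{equation}
By LP duality, there is a $\lambda$ with $\val(\lambda)=\phi(B,Q)$ and $y_p:=\sum_S\lambda_{p,S}\le c(E)$ for all $p\in Q$. Then \eqref{eq:weak} gives (a).

For (b), we may discard further elements at random, so that each is kept with probability exactly $1-\eta$. Let $\lambda'$ be the restriction of $\lambda$ to $Q'$, with loads $\ell'_e$. By \eqref{eq:weak}, $\phi(B,Q')\ge\val(\lambda')$. In expectation, the first sum in $\val$ is multiplied by exactly $1-\eta$. For the second sum, convexity gives $(\ell'_e-c_e)^+\le(\ell'_e/\ell_e)(\ell_e-c_e)^+$ when $\ell_e>0$, and $\Ex[\ell'_e]=(1-\eta)\ell_e$. Hence $\Ex\,\val(\lambda')\ge(1-\eta)\val(\lambda)$.
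\end{proof}

The third fact says that, around a fixed position, few price vectors can outweigh all the others. We write $y(I)=\sum_{p\in I}y_p$.

\begin{lemma}\label{lem:good}
Let $y^1,\dots,y^K$ be nonnegative vectors on the positions, with sum $y$, and let $\theta>0$. Call a position $p$ \emph{$i$-good} if every interval $I\ni p$ satisfies
$y^i(I)\le\theta+\sum_{j\ne i}y^j(I)$.
Then each position is $i$-good for all but at most $4\ln(1+\|y\|_1/\theta)$ indices $i$.
\end{lemma}

\begin{proof}
Fix $p$, and write $[p,x]$ for the interval with ends $p$ and $x$, in either order. Put
\[
\omega_i=\sum_x\frac{y^i_x}{\theta+y([p,x])}.
\]
If the interval $I$ shows that $p$ is not $i$-good, then $\omega_i\ge y^i(I)/(\theta+y(I))>1/2$. On the other hand, $\sum_i\omega_i\le2\ln(1+\|y\|_1/\theta)$. This follows by applying $(b-a)/b\le\ln(b/a)$ to the terms $y_x/(\theta+y([p,x]))$ and telescoping on each side of $p$.
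\end{proof}

\subsection{The Purchase}\label{sec:purchase}

We return to the setting of Lemma~\ref{lem:split} and drop the subscript of $\Psi_\cC$. Let $F_0$ be $F$ together with the marks of one independent copy of $X\cup Y$. We then perform $L=hK$ rounds.

In round $t$, draw a fresh copy of $X$, again denoted by $X$, and fresh copies $Y_1,\dots,Y_K$ of $Y$, all independent. For every channel $\gamma\in\cC$ and every $i$, choose by a fixed rule
\begin{itemize}
\item a set $Z_{\gamma,i}$ attaining $\phi_\gamma\bigl(F\cup\Sigma(X\cup Y_i),\,X\cup Y_i\bigr)$, and
\item a set $W_{\gamma,i}$ attaining $\phi_\gamma\bigl(F_{t-1}\cup\Sigma(Y_i),\,Y_i\bigr)$.
\end{itemize}
Let $F_t$ be the union of $F_{t-1}$, all these sets, and $\Sigma(X\cup Y_1\cup\dots\cup Y_K)$. Finally, let $F^+=F_L$.

Let $\tilde X$ and $\tilde Y$ be copies of $X$ and $Y$ that are independent of all rounds, and put
\[
a_t=\Ex\,\Psi(F_t,\tilde X) \qquad\text{and}\qquad b_t=\Ex\,\Psi(F_t,\tilde Y).
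\]
Both sequences are nonincreasing. We have $a_0\le\psi$, since $F_0$ contains the marks of a copy of $Y$ that is independent of $\tilde X$. Likewise $b_0\le\psi$. Round $t$ has expected cost at most $K(\psi+b_{t-1}+\mu)$. Hence $\Ex\,c(F^+\setminus F)\le\mu+LK(2\psi+\mu)=O(h^5)(\psi+\mu)$, as required.

\subsection{Analysis of the Purchase}\label{sec:splitanalysis}

Fix a round $t$ and a channel $\gamma$ with anchor $\alpha=(u,D,H)$, and omit the subscript $\gamma$. Define
\[
\begin{aligned}
B&=F_{t-1}\cup\Sigma(X\cup Y_1\cup\dots\cup Y_K), &\qquad B^*&=B\cup\textstyle\bigcup_jW_j,\\
B_i&=B\cup\textstyle\bigcup_{j\ne i}W_j, & \Bhat_i&=B_i\cup\textstyle\bigcup_{j\ne i}Z_j.
\end{aligned}
\]
Let $\Delta_i=c(W_i)-\phi(\Bhat_i,Y_i)\ge0$. This is the amount that $Y_i$ saves when the edges bought for the other samples are free. Put $\theta=c(E)/m^7$. The next lemma involves no expectations.

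\begin{lemma}\label{lem:core}
If the class of $\gamma$ contains no two conflicting requests of $X\cup Y_1\cup\dots\cup Y_K$, then
\begin{equation}\label{eq:core}
\frac1K\sum_ic(Z_i)\ \ge\ \Bigl(1-\frac1h\Bigr)\phi(B^*,X)+\frac1K\sum_i\phi(\Bhat_i,Y_i)-\sum_j\Delta_j-m\theta.
\end{equation}
\end{lemma}

\begin{proof}
Discard the requests outside the class of $\gamma$ and those with terminal in $D$, since they impose no constraints.

\emph{Ordering the requests.} Write $q\preceq q'$ if every $\alpha$-cut that is small in $B$ and contains $v_{q'}$ also contains $v_q$. This relation is transitive. It is total, because $B\supseteq H\cup\Sigma_q\cup\Sigma_{q'}$, so that an incomparable pair would conflict. List the requests accordingly as $(v_1,r_1),\dots,(v_s,r_s)$, and put $v_0=u$ and $r_0=0$. We identify requests with their positions.

Let $B'\supseteq B$. An $\alpha$-cut $S\ni v_p$ with $d_{B'}(S)<r_p$ is small in $B$, and hence lies in $\cS_p$. So $B'$ serves the request $p$ in $\gamma$ if and only if $\kappa_p(B')\ge r_p$. Thus the two meanings of $\phi$ agree on supersets of $B$.

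\emph{A joint solution is worth little to the other samples.} Let $y^i$ be the price vector from Lemma~\ref{lem:prices}(a) for $\Bhat_i$ and $Y_i$. Let $\Gamma_i=\kappa(B_i\cup Z_i)-\kappa(B_i)$. Take $j\ne i$. We have $\kappa(B_i)\ge r$ on $Y_j$, since $B_i\supseteq B\cup W_j$. We also have $B_i\cup Z_i\subseteq\Bhat_j\cup W_j$. Hence
\begin{equation}\label{eq:gain}
\langle y^j,\Gamma_i\rangle\le\langle y^j,\kappa(\Bhat_j\cup W_j)-r\rangle\le c(W_j)-\phi(\Bhat_j,Y_j)=\Delta_j.
\end{equation}

\emph{Dividing the joint solution.} Fix $i$, and let $Q_i$ be the set of requests of $X$ that are $i$-good in the sense of Lemma~\ref{lem:good}. Apply Lemma~\ref{lem:intervals} to $B_i$ and $Z_i$, so that $\Gamma_i=\sum_a\one_{I_a}$ with at most $m$ terms. Let $J$ be the set of indices $a$ such that $I_a$ meets $Q_i$. Put $Z'=\bigcup_{a\in J}P_a$ and $Z''=Z_i\setminus Z'$.

We have $\kappa(B_i\cup Z_i)\ge r$ on $X\cup Y_i$. Every interval that contains a position of $Q_i$ has its index in $J$, so $\kappa(B_i\cup Z')\ge r$ on $Q_i$. As $B_i\subseteq B^*$, this gives
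\begin{equation}\label{eq:first}
c(Z')\ge\phi(B^*,Q_i).
\end{equation}
The set $Z''$ contains $P_a$ for all $a\notin J$. So on $Y_i$ we have
$\kappa(\Bhat_i\cup Z'')\ge\kappa(B_i\cup Z'')\ge r-\sum_{a\in J}\one_{I_a}$.
Each $I_a$ with $a\in J$ contains an $i$-good position. By Lemma~\ref{lem:prices}(a) and \eqref{eq:gain},
\begin{equation}\label{eq:second}
\begin{aligned}
c(Z'')&\ge\phi(\Bhat_i,Y_i)-\sum_{a\in J}y^i(I_a)\\
&\ge\phi(\Bhat_i,Y_i)-m\theta-\sum_{j\ne i}\langle y^j,\Gamma_i\rangle
\ \ge\ \phi(\Bhat_i,Y_i)-m\theta-\sum_j\Delta_j.
\end{aligned}
\end{equation}

\emph{Averaging over $i$.} The sum of all prices is at most $K2^hc(E)\le m^2c(E)$. By Lemma~\ref{lem:good}, each request of $X$ is missing from at most $4\ln(1+m^9)\le36h=K/h$ of the sets $Q_i$. Lemma~\ref{lem:prices}(b), with $i$ uniformly random, gives
\[
\frac1K\sum_i\phi(B^*,Q_i)\ge\Bigl(1-\frac1h\Bigr)\phi(B^*,X).
\]
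Adding \eqref{eq:first} and \eqref{eq:second} and averaging over $i$ proves \eqref{eq:core}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:split}]
The right-hand side of \eqref{eq:core} never exceeds $2c(E)$. So for a channel with a conflict, the inequality holds once we subtract $2c(E)$ from that side. We now sum over all channels and take expectations.

By definition, $\Ex\sum_\gamma c(Z_{\gamma,i})=\psi$ and $\Ex\sum_\gamma c(W_{\gamma,i})=b_{t-1}$. For each channel, $B^*$ is the union of $\Sigma(X)$ and the set
\[
F_{t-1}\cup\bigcup_j\bigl(\Sigma(Y_j)\cup W_j\bigr),
\]
which is independent of $X$ and contained in $F_t$. We may therefore replace $X$ by $\tilde X$ without changing $\Ex\,\phi(B^*,X)$, and then enlarge the displayed set to $F_t$. This shows that $\Ex\sum_\gamma\phi(B^*,X)\ge a_t$. In the same way, $\Bhat_i$ is the union of $\Sigma(Y_i)$ and the set
\[
F_{t-1}\cup\Sigma(X)\cup\bigcup_{j\ne i}\bigl(\Sigma(Y_j)\cup W_j\cup Z_j\bigr),
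\]
which is independent of $Y_i$ and contained in $F_t$. Hence $\Ex\sum_\gamma\phi(\Bhat_i,Y_i)\ge b_t$, and so $\Ex\sum_\gamma\Delta_i\le b_{t-1}-b_t$.

Put $\zeta=(2\nu+m^{-4})\,c(E)$. Since $|\cC|\,m\theta\le m^{-4}c(E)$, we obtain for every round $t$
\[
\psi\ge\Bigl(1-\frac1h\Bigr)a_t+b_t-K(b_{t-1}-b_t)-\zeta.
\]
Average this over the $L=hK$ rounds. The differences telescope, and $a_t\ge a_L$ and $b_t\ge b_L$. Therefore
\[
a_L+b_L\le\psi+\frac{a_L+b_0}{h}+\zeta\le\Bigl(1+\frac2h\Bigr)\psi+\zeta.\qedhere
\]
\end{proof}

This completes the proofs of Proposition~\ref{prop:bayes} and Theorem~\ref{thm:main}.

\end{document}
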